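\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Sp{\mathbb{S}}
\def\M{\mathbb{M}}
\def\E{\mathbb{E}}
\def\cV{\mathcal{V}}
\def\cP{\mathcal{P}}
\def\cT{\mathcal{T}}
\def\cW{\mathcal{W}}
\def\cF{\mathcal{F}}
\def\cC{\mathcal{C}}
\def\one{\mathbf{1}}
\def\ho{\mathring{h}}
\def\p{\partial}
\def\n{\nabla}
\def\Si{\Sigma}
\def\s{\sigma}
\def\vp{\varphi}
\def\ep{\varepsilon}
\def\<{\langle}
\def\>{\rangle}
\def\cyc{\textstyle\sum_{\rm cyc}}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title{Rigidity of stable capillary clusters in a ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the interfaces of a stable equilibrium of at most $n+2$ immiscible fluids in a ball of $\R^{n+1}$ or $\Sp^{n+1}$ are pieces of spheres, provided the surface tensions and contact angles satisfy a natural compatibility condition. No symmetry, embeddedness or minimality is assumed. For three fluids, the interfaces of a connected stable equilibrium lie on three spheres through a common $(n-1)$-sphere when the condition holds strictly. More generally, $m$ fluids in a container with $p$ spherical walls have spherical interfaces in stable equilibrium whenever $p+m\le n+3$, and the number $n+3$ cannot be increased. The proof rests on an exact formula for the second variation along test functions with values in a Clifford module.
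\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\M$ be $\R^{n+1}$ or the unit sphere $\Sp^{n+1}$, $n\ge2$, and let $B\subset\M$ be a container filled with $m\ge 2$ immiscible fluids. If the fluids occupy regions $\Omega_1,\dots,\Omega_m$ with interfaces $\Si_{ij}$, their energy is
\begin{equation}\label{energy}
E=\sum_{i<j}\s_{ij}|\Si_{ij}|-\sum_i\beta_i\,|\p\Omega_i\cap\p B|,
\end{equation}
where $\s_{ij}>0$ are the surface tensions and $\beta_i\in\R$ the wetting coefficients. We call a critical point of $E$ at fixed volumes a \emph{capillary cluster}. Its interfaces have constant mean curvature, and they meet each other and the wall at the constant angles given by Young's laws. For $m=2$ this is a capillary hypersurface, see \cite{Finn}. For $\s_{ij}=1$ and $\beta_i=0$ it is a partition of $B$ by soap films.

The equilibria that one can observe are the stable ones. For two fluids in a ball they are known. Stable closed hypersurfaces of constant mean curvature are spheres by \cite{BDC,BDCE}. The corresponding problem in a ball was taken up by Ros--Vergasta \cite{RV} and Ros--Souam \cite{RS}, settled for free boundary surfaces by Nunes \cite{Nunes}, and solved in full by Wang--Xia \cite{WX}: \emph{a stable immersed capillary hypersurface in a ball of a space form is totally umbilical.} The present paper deals with the following question.

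\medskip
\emph{Does stability still force the interfaces to be spherical when the ball contains three or more fluids?}
\medskip

Some bound on $m$ must be expected, since simulations of Sullivan suggest that a minimizing cluster of six bubbles in $\R^3$ can have a non-spherical interface, see \cite{Milman}. The closest earlier results are the following.
\begin{enumerate}
\item In the absence of walls, the minimizers have been determined by Hutchings--Morgan--Ritor\'e--Ros \cite{HMRR} for double bubbles in $\R^3$, by Lawlor \cite{Lawlor} for double bubbles with unequal tensions, by Milman--Neeman \cite{MN} for triple and quadruple bubbles, and recently by Z.~Wang \cite{ZW} in the whole range of Sullivan's conjecture.
\item In the absence of walls and for equal tensions, Milman--Neeman \cite{MN} proved that a stable cluster \emph{with a hyperplane of symmetry} has spherical interfaces.
\item In the plane, where the interfaces are automatically circular, see Morgan--Wichiramala \cite{MW} for stable double bubbles and Ca\~nete--Ritor\'e \cite{CR} for partitions of a disk into three regions.
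\end{enumerate}

The method of \cite{WX} does not carry over. Its test functions have coefficients depending on the mean curvature and the contact angle. These differ from one interface to the next, so the corresponding variations tear the cluster apart along its triple junctions. Moreover, the second variation contains integrals of unknown curvatures over the junctions and over the wall, and there are $m-1$ volume constraints to satisfy.

We assume that there are points $a_1,\dots,a_m$ and a unit vector $e$ in some Euclidean space such that
\begin{equation}\label{cond1}
\s_{ij}=|a_i-a_j|,\qquad \beta_i-\beta_j=\<a_i-a_j,e\>.
\end{equation}
For two fluids this only says that the contact angle is real. For any $m$ it holds for soap films and for all nearby coefficients. For three fluids it is forced by Young's laws as soon as a triple junction reaches the wall: at such a point take $a_i-a_j=-\s_{ij}\nu_{ij}$, where $\nu_{ij}$ is the unit normal of $\Si_{ij}$, and let $e$ be the outward normal of the wall.

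Throughout the paper, hyperplanes count as spheres. The precise definition of a cluster is given in Section \ref{sec2}. It allows self-intersections, disconnected fluid regions and a singular set of zero capacity.

\begin{theorem}\label{thmA}
Let $B$ be a ball in $\R^{n+1}$ or $\Sp^{n+1}$ and assume \eqref{cond1}. Then every stable capillary cluster of $m\le n+2$ fluids in $B$ is totally umbilical, that is, each component of each interface is a piece of a sphere.
\end{theorem}

For three fluids we also determine how the spheres are placed. The independence assumption below holds for soap films, and whenever a triple junction meets the wall transversally.

\begin{theorem}\label{thmB}
In Theorem \ref{thmA} let $m=3$, and let $a_1-a_3$, $a_2-a_3$, $e$ be linearly independent. If the cluster is connected and all three fluids occur, then $\Si_{12},\Si_{23},\Si_{31}$ lie on three spheres through a common $(n-1)$-sphere.
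\end{theorem}

The main ingredient is an exact formula for the second variation $Q$. It is easiest to state for one hypersurface $\Si$ in the Euclidean unit ball, with normal $\nu$, mean curvature $nk$, traceless second fundamental form $\ho$ and contact angle $\theta$. For $w\in\mathbb C^{n+1}$ and $c\in\mathbb C$ put
\[
V=w\cdot x+c,\qquad f=V+e^{i\theta}(w+cx)\cdot\nu .
\]
Then
\begin{equation}\label{model}
Q({\rm Re} f)+Q({\rm Im} f)=-\int_\Si|\ho|^2|V|^2dA-n\int_\Si\big|\p_\nu V-kV-e^{i\theta}c\big|^2dA .
\end{equation}
The mean curvature does not occur in $f$, and $\theta$ occurs only as the angle between the two coefficients $1$ and $e^{i\theta}$. For a cluster we replace these coefficients by Clifford multiplication with the unit vectors $(a_i-a_j)/\s_{ij}$ and $e$. The resulting variations keep the junctions intact, all curvature integrals over the junctions and the wall cancel, and \eqref{model} remains true.

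Several elements of this construction come from earlier work. Conformal Killing fields and their Minkowski formulae are the basis of \cite{WX}, and the functions $w\cdot\nu$ were used for free boundary minimal surfaces in \cite{FS}. Milman--Neeman \cite{MN} combined conformal fields with ``skew fields'', which are linear functions multiplied by constants $c_i-c_j$. They cancelled the junction terms by a trace over $c$ and met the volume constraints by symmetry. Here Clifford multiplication achieves the same cancellation at the cost of only $m-1$ conditions, so that symmetry is not needed. The wall terms are handled by a new quadratic formula of Minkowski type, Proposition \ref{mink}(iii).

\medskip

The method also applies to containers with several walls, such as wedges, trihedral corners, half-balls and lenses. Let $B$ be bounded by $p\ge1$ spheres, with wetting coefficients $\beta_i^\alpha$ on the $\alpha$-th wall. Let $g_{\alpha\gamma}$ be the inversive product of two walls (see Section \ref{sec3}); it equals the inner product of their outward unit normals at any common point. We assume that there are points $a_i$ and \emph{linearly independent} vectors $e_1,\dots,e_p$ in a Euclidean space $\R^d$ with
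\begin{equation}\label{cond2}
\s_{ij}=|a_i-a_j|,\qquad \beta^\alpha_i-\beta^\alpha_j=\<a_i-a_j,e_\alpha\>,\qquad g_{\alpha\gamma}=\<e_\alpha,e_\gamma\>.
\end{equation}
For $p=1$ this is \eqref{cond1}. For two fluids in a wedge it is the condition of Concus--Finn \cite{CF} under which a plane can meet both walls at the prescribed angles.

\begin{theorem}\label{thmC}
Assume \eqref{cond2}. A capillary cluster which is not totally umbilical has Morse index at least $n+3-p$. In particular, every stable capillary cluster is totally umbilical if
\[
p+m\le n+3 .
\]
\end{theorem}

The index bound is attained for every $p\le n+2$, and there is a stable non-umbilical example with $p+m=n+4$, see Subsection \ref{sharp}. In $\R^3$ the theorem covers four fluids in a ball, three in a wedge or a half-ball, and two in a container with three walls. For two fluids and planar walls there are earlier results \cite{AS,CK,LX,Souam}, some of which allow angles outside the range \eqref{cond2}.

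\begin{remark}
The proofs do not depend on which side of a wall the container lies. Thus Theorems \ref{thmA} and \ref{thmB} hold equally for bounded clusters in a half-space or outside a ball, that is, for compound drops resting on a plane or on a sphere.
\end{remark}

\begin{remark}
Unlike \cite{WX}, we do not treat hyperbolic space, because our test functions use a square root of the ambient curvature. We do not know whether $m\le n+2$ is optimal in Theorem \ref{thmA}. Nor do we study which spherical clusters are stable; without walls see \cite{MX}.
\end{remark}

The paper is arranged as follows. Section \ref{sec2} defines capillary clusters and their second variation. In Section \ref{sec3} we prove three Minkowski type formulae. In Section \ref{sec4} we establish the general form of \eqref{model} and deduce Theorem \ref{thmC}, which contains Theorem \ref{thmA}. Theorem \ref{thmB} is proved in Section \ref{sec5}. Appendix \ref{app} contains a fact from linear algebra.

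\section{Preliminaries on Capillary Clusters}\label{sec2}

Let $K\in\{0,1\}$ be the curvature of $\M$. A \emph{cluster} $\Si$ consists of finitely many connected $n$-manifolds with boundary, called \emph{sheets}, and a smooth two-sided immersion $x$ of each of them into $\M$. Every sheet is labelled by a pair of distinct fluids, $\Si_{ij}$ is the union of the sheets with label $\{i,j\}$, and $\nu_{ij}=-\nu_{ji}$ is the unit normal pointing from $i$ to $j$. We write
\[
h(v,w)=\<\bar\n_v\nu,w\>,\qquad H={\rm tr}\,h=nk,\qquad \ho=h-kg,
\]
and $\mu$ for the outward unit conormal of a sheet. The indices $ij$ are usually omitted.

The boundary components of the sheets are of two kinds. Those of the first kind are each mapped into one wall; their union is $\p\Si$. Those of the second kind are identified in threes, compatibly with $x$, and form the \emph{junction} $\Gamma$. The three sheets at a point of $\Gamma$ have labels $ij,jl,li$. Their conormals span the normal plane of $\Gamma$, and the three frames $(\nu,\mu)$ give this plane the same orientation. We write $\cyc$ for the sum over these three oriented sheets. An integral over $\Gamma$ always includes this sum.

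Points where four fluids meet, or where a junction reaches a wall, or a sheet reaches an edge of $B$, are left out of $\Si$. So the sheets need not be compact. Instead we require:
\begin{itemize}
\item[(R)] $x(\Si)$ is bounded, $\Si$ has finite area, and there are Lipschitz functions $\chi_s:\Si\to[0,1]$ with compact support such that $\int_\Si|\n\chi_s|^2dA\to0$ as $s\to\infty$, and $\chi_s=1$ on any given compact set for large $s$.
\end{itemize}
Here a function on $\Si$ has the same value on the three sheets at a junction point. By the logarithmic cut-off, (R) holds when the sheets are compact $C^1$ immersed manifolds with corners from which the corners have been removed. This includes the tetrahedral points of soap films \cite{Taylor}.

The cluster is \emph{capillary} if it satisfies the Euler--Lagrange equations of \eqref{energy} at fixed volumes. That is, there are constants $\lambda_i$ with
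\begin{align}
&\s_{ij}H_{ij}=\lambda_i-\lambda_j &&\text{on }\Si_{ij},\label{laplace}\\
&\cyc\s\mu=0,\quad\text{equivalently}\quad\cyc\s\nu=0 &&\text{on }\Gamma,\label{neumann}\\
&\bar N=\sin\theta\,\mu-\cos\theta\,\nu,\qquad \s_{ij}\cos\theta=\beta_i^\alpha-\beta_j^\alpha &&\text{on }\p\Si.\label{young}
\end{align}
In the last line $\bar N$ is the outward unit normal of the wall $\alpha$ in question, and $\theta\in(0,\pi)$. We denote the principal curvature of this wall by $\kappa$.

\begin{prop}\label{basic}
Along $\p\Si$ we have $h(\mu,v)=0$ for $v$ tangent to $\p\Si$. Along $\Gamma$, the number $h(\mu,v)$ is the same on the three sheets for $v$ tangent to $\Gamma$, and $\cyc\s h(\mu,\mu)=0$.
\end{prop}

\begin{proof}
We have $h(\mu,v)=\<\bar\n_v\nu,\mu\>$, and this does not change when the frame $(\nu,\mu)$ is rotated by a constant angle. On $\p\Si$ such a rotation takes $\nu$ to $\bar N$, and $\bar\n_v\bar N=\kappa v$. On $\Gamma$ the three frames differ by constant angles, by \eqref{neumann}. Finally $\cyc\s h(v,v)=-\<\bar\n_vv,\cyc\s\nu\>=0$, and $\cyc\s H=0$ by \eqref{laplace}.
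\end{proof}

A family of locally Lipschitz functions $f_{ij}=-f_{ji}$ on the $\Si_{ij}$ is \emph{admissible} if $\cyc\s f=0$ on $\Gamma$. This means that there is a vector $\xi$ normal to $\Gamma$ with $f=\<\xi,\nu\>$ on all three sheets. We then put $f^*=\<\xi,\mu\>$. Let $\cF$ be the space of admissible functions with compact support. For smooth admissible $f$ define
\[
Lf=\Delta f+(|h|^2+nK)f,\qquad Jf=\p_\mu f-h(\mu,\mu)f^*,\qquad Rf=\p_\mu f-qf
\]
on $\Si$, $\Gamma$ and $\p\Si$ respectively, where $q=\kappa/\sin\theta+\cot\theta\,h(\mu,\mu)$.

The second variation of $E$ along a volume-preserving variation with normal velocity $f$ is $Q(f)=Q(f,f)$, where
\begin{align}
Q(f_1,f_2)&=\int_\Si\s\big(\<\n f_1,\n f_2\>-(|h|^2+nK)f_1f_2\big)dA\notag\\
&\qquad-\int_\Gamma\s h(\mu,\mu)f_1f_2^*\,ds-\int_{\p\Si}\s qf_1f_2\,ds\label{Q1}\\
&=-\int_\Si\s f_1Lf_2\,dA+\int_\Gamma\s f_1Jf_2\,ds+\int_{\p\Si}\s f_1Rf_2\,ds.\label{Q2}
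\end{align}
Here $f_1\in\cF$, and $f_2$ is admissible, and smooth in \eqref{Q2}. For the first and last terms of \eqref{Q2} see \cite{RS}. The middle term is the derivative of the term $\int_\Gamma\s\<\mu,\xi\>ds$ in the first variation: the derivative of $\mu$ has the component $\<\bar\n_\mu\xi,\nu\>\nu=(Jf)\nu$ normal to $\Gamma$. See also \cite{HMRR,DG}. The form $Q$ is symmetric by Proposition \ref{basic}, because $f_1f_2^*-f_2f_1^*$ is the same on the three sheets.

The cluster is \emph{stable} if $Q(f)\ge0$ for all $f\in\cF$ with $\sum_j\int_{\Si_{ij}}f_{ij}\,dA=0$ for every $i$. Its \emph{Morse index} $\ind\Si$ is the supremum of the dimensions of the subspaces of $\cF$ on which $Q$ is negative definite. By approximation, both notions are unchanged if only smooth $f$ are allowed. The $m$ volume conditions add up to zero, so
\begin{equation}\label{indstable}
\ind\Si\le m-1\quad\text{if $\Si$ is stable.}
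\end{equation}
For functions with values in a Euclidean space, $Q$ denotes the sum over the components.

From now on $\Si$ is a capillary cluster and \eqref{cond2} holds. Define the unit vector
\[
u=\frac{a_i-a_j}{\s_{ij}}\in\R^d\quad\text{on }\Si_{ij}.
\]

\begin{prop}\label{uprop}
The function $u$ is admissible, $\<u,u^*\>=0$ on $\Gamma$, and $\<u,e_\alpha\>=\cos\theta$ on the part of $\p\Si$ in the wall $\alpha$.
\end{prop}

\begin{proof}
Clearly $\cyc\s u=0$. A linear relation with nonzero coefficients among three unit vectors determines their inner products. Hence, by \eqref{neumann}, there is a linear isometry $\iota$ of the normal plane of $\Gamma$ into $\R^d$ with $\iota(\nu)=u$ on all three sheets. Then $u^*=\iota(\mu)$ is orthogonal to $u$. The last claim follows from \eqref{cond2} and \eqref{young}.
\end{proof}

\section{Minkowski Type Formulae for Capillary Clusters}\label{sec3}

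\subsection{Spheres and conformal Killing fields}\

We use the Lorentzian model of M\"obius geometry. Let $\cV$ be the $(n+3)$-dimensional space of functions on $\M$ spanned by $1,x_1,\dots,x_{n+1},|x|^2$ if $K=0$, and by $1,x_1,\dots,x_{n+2}$ if $K=1$. Each $U\in\cV$ satisfies
\begin{equation}\label{hess}
\bar\n^2U=(\tau_U-KU)\bar g
\end{equation}
with a constant $\tau_U$. By differentiation,
\begin{equation}\label{lorentz}
(U,W)=\<\bar\n U,\bar\n W\>-\tau_UW-\tau_WU+KUW
\end{equation}
is constant on $\M$. It is an inner product of signature $(n+2,1)$ on $\cV$. The constant function $\one$ satisfies $(U,\one)=-\tau_U$ and $(\one,\one)=-K$.

Oriented spheres are the zero sets of the functions $S\in\cV$ with $(S,S)=1$. The unit normal is $\bar\n S$ and the principal curvature is $\tau_S$. Let $S_1,\dots,S_p$ correspond to the walls with their outward normals. By definition $g_{\alpha\gamma}=(S_\alpha,S_\gamma)$. This matrix is positive definite by \eqref{cond2}, while $(\one,\one)\le0$. Therefore
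\[
\cP={\rm span}\{\one,S_1,\dots,S_p\}
\]
has dimension $p+1$. On the part of $\p\Si$ in the wall $\alpha$ we write $S=S_\alpha$ and $e=e_\alpha$.

For a point $x$ and a vector $v\in T_x\M$ define $X,\hat v\in\cV$ by $(U,X)=U(x)$ and $(U,\hat v)=dU(v)$ for all $U\in\cV$. By \eqref{lorentz}, the sphere through $x$ with unit normal $v$ and principal curvature $c$ corresponds to $\hat v-cX$. In particular $S=\hat{\bar N}-\kappa X$ on $\p\Si$, and
\[
Y=\hat\nu-kX
\]
is the unit vector of the mean curvature sphere of $\Si$, known as the conformal Gauss map \cite{Bryant}. It is admissible by \eqref{laplace} and \eqref{neumann}. We record that
\begin{equation}\label{products}
(\one,X)=1,\quad(\one,Y)=-k\ \text{ on }\Si,\qquad (S,X)=0,\quad(S,Y)=-\cos\theta\ \text{ on }\p\Si .
\end{equation}
On $\p\Si$ we put $\delta=\ho(\mu,\mu)$ and $\tilde Y=Y-\delta X$.

\begin{prop}\label{XY}
For tangent vectors $v$ we have $dX(v)=\hat v$ and $dY(v)=dX(\ho v)$. Moreover
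\begin{align}
&\Delta X=-n\big(\one+kY+(K+k^2)X\big),\qquad \Delta Y=-|\ho|^2(Y+kX),\label{lapXY}\\
&LX=|\ho|^2X-n(\one+kY),\qquad \sin\theta\,(\hat\mu-qX)=S+\cos\theta\,\tilde Y\ \text{ on }\p\Si.\label{LX}
\end{align}
\end{prop}

\begin{proof}
Let $U\in\cV$. By \eqref{hess} we have $\n^2U=(\tau_U-KU)g-(\p_\nu U)h$ and $\n(\p_\nu U-kU)=\ho\,\n U$. By the Codazzi equation $\ho$ is divergence free. This gives the formulae for $dY$, $\Delta X$ and $\Delta Y$. The formula for $LX$ follows from $|h|^2=|\ho|^2+nk^2$. On $\p\Si$, \eqref{young} gives
\[
S=\sin\theta\,\hat\mu-\cos\theta\,Y-(\kappa+k\cos\theta)X,
\]
and $q\sin\theta=\kappa+(k+\delta)\cos\theta$.
\end{proof}

For a skew bilinear form $\omega$ on $\cV$ put $\vp_\omega=\omega(X,Y)=\omega(X,\hat\nu)$. These are the normal components of the conformal Killing fields of $\M$. We do not require the fields to be tangent to the walls.

\begin{prop}\label{conf}
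The function $\vp_\omega$ is admissible, and $J\vp_\omega$ has the same value on the three sheets at each point of $\Gamma$. For all $f\in\cF$,
\begin{equation}\label{Qconf}
Q(f,\vp_\omega)=n\int_\Si\s f\,\omega(\one,Y)\,dA+\int_{\p\Si}\frac{\s f}{\sin\theta}\,\omega(S,\tilde Y)\,ds .
\end{equation}
\end{prop}

\begin{proof}
Admissibility is clear, with $\vp_\omega^*=\omega(X,\hat\mu)$. If $v_r$ is an orthonormal frame of $\Gamma$, then
\[
J\vp_\omega=\omega(\hat\mu,\hat\nu)+\sum_rh(\mu,v_r)\,\omega(X,\hat v_r).
\]
The first term depends only on the oriented normal plane, and the second is the same on the three sheets by Proposition \ref{basic}. So the junction term in \eqref{Q2} vanishes.

Since $\ho$ is symmetric and $\omega$ is skew, the trace of $\omega(dX,dY)$ is zero. Hence \eqref{lapXY} gives $L\vp_\omega=-n\,\omega(\one,Y)$. On $\p\Si$ we have $\p_\mu Y=\delta\hat\mu$ by Proposition \ref{basic}. Therefore
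\[
R\vp_\omega=\omega(\hat\mu-qX,Y)+\delta\,\omega(X,\hat\mu)=\omega(\hat\mu-qX,\tilde Y)=\frac{\omega(S,\tilde Y)}{\sin\theta}.\qedhere
\]
\end{proof}

\subsection{Three Minkowski type formulae}\

Because of the singular set we state the formulae with a weight. Let $\psi$ be a Lipschitz function on $\Si$ with compact support, and set
\[
dA_\psi=\s\psi^2dA,\qquad ds_\psi=\frac{\s\psi^2}{\sin\theta}\,ds .
\]
For two quantities depending on $\psi$ we write $I\simeq I'$ if
\begin{equation}\label{error}
|I-I'|\le C\int_\Si\Big(|\n\psi|^2+|\psi||\n\psi|(1+|h|)\Big)dA
\end{equation}
with $C$ independent of $\psi$. When $\Si$ is compact, one may take $\psi=1$ and read $\simeq$ as equality.

The functions $X$, $Y$ are bounded, with derivatives bounded by $C(1+|h|)$. For admissible functions $f_1,f_2$ with these two properties, \eqref{Q1} gives
\begin{align}
Q(\psi f_1)-Q(\psi^2f_1,f_1)&=\int_\Si\s f_1^2|\n\psi|^2dA\simeq0,\label{loc1}\\
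Q(\psi^2f_1,f_2)-Q(\psi^2f_2,f_1)&=2\int_\Si\s\psi\<\n\psi,f_1\n f_2-f_2\n f_1\>dA\simeq0.\label{loc2}
\end{align}

\begin{prop}\label{mink}
Below, $P$ ranges over $\cP$ and $v,v',w$ range over $\cV$.

{\rm(i)} If $\omega$ is a skew bilinear form on $\cV$, then
\[
\int_{\p\Si}\omega(X,S+\cos\theta\,Y)\,ds_\psi\simeq-n\int_\Si\omega(X,\one+kY)\,dA_\psi .
\]

{\rm(ii)} Let $\Psi(P,v,w)$ be trilinear with $\Psi(P,v,v)=\Psi(P,v,P)=0$. Let $c$ be an admissible function which is constant on each sheet. Then
\[
\int_{\p\Si}c\,\Psi(S,X,Y)\,ds_\psi\simeq-n\int_\Si c\,\Psi(\one,X,Y)\,dA_\psi .
\]

{\rm(iii)} Let $T(v,v';P,w)$ be multilinear and skew in $v,v'$, with
\begin{equation}\label{Tcond}
T(v,v';P,P)=0,\qquad T(P,w;P,w)=0 .
\end{equation}
Then
\[
\int_{\p\Si}T(X,Y;S,\tilde Y)\,ds_\psi\simeq-n\int_\Si T(X,Y;\one,Y)\,dA_\psi .
\]
\end{prop}

\begin{proof}
(i) Apply the divergence theorem on each sheet to the one-form $\s\psi^2\omega(X,dX)$. The divergence of $\omega(X,dX)$ is $\omega(X,\Delta X)=-n\,\omega(X,\one+kY)$. The junction terms cancel by \eqref{neumann}, and the wall term is given by \eqref{LX}.

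(ii) By Proposition \ref{algebra}(i) we may assume that $\Psi$ is an alternating form on $\cV$. By Proposition \ref{XY} and the symmetry of $\ho$, the one-form $\Psi(dX,X,Y)$ has divergence $-n\Psi(\one,X,Y)$. Its value on $\mu$ is $\Psi(S,X,Y)/\sin\theta$ along $\p\Si$. Along $\Gamma$ it is $\Psi(\hat\mu,X,\hat\nu)$, which is the same on the three sheets. Multiply the one-form by $\s c\psi^2$, and use the divergence theorem together with $\cyc\s c=0$.

(iii) By Proposition \ref{algebra}(ii) it suffices to treat two cases. If $T$ is an alternating $4$-form, both integrands vanish, because $\tilde Y$ lies in the span of $X$ and $Y$. If $T=\omega\otimes\omega'-\omega'\otimes\omega$ with skew forms $\omega,\omega'$, then by \eqref{Qconf} the left side minus the right side is $Q(\psi^2\vp_\omega,\vp_{\omega'})-Q(\psi^2\vp_{\omega'},\vp_\omega)$. Now use \eqref{loc2}.
\end{proof}

\begin{remark}
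Part (i) is the first variation along a conformal field, and (ii) extends a flux formula of Ainouz--Souam \cite{AS}. The Minkowski formula of \cite{WX} is a combination of these two. Part (iii) will remove the unknown curvature $\delta$ from the wall integrals.
\end{remark}

\section{Rigidity of Stable Capillary Clusters}\label{sec4}

\subsection{Test functions with values in a Clifford module}\

After enlarging $d$, choose $\ep\in\R^d$ orthogonal to all $a_i-a_j$ and all $e_\alpha$, with $|\ep|^2=K$. For $P=c_0\one+\sum c_\alpha S_\alpha\in\cP$ put
\[
e_P=c_0\ep+\sum c_\alpha e_\alpha,\qquad\bar P=-c_0\one+\sum c_\alpha S_\alpha .
\]
By \eqref{cond2} and $(\one,\one)=-K$,
\begin{equation}\label{PP}
|e_P|^2=(\bar P,P).
\end{equation}

Let $\E$ be a Euclidean space of dimension $D>0$ on which each $b\in\R^d$ acts, linearly in $b$, as a symmetric operator with square $|b|^2$. For example, take $\E=\Lambda^*\R^d$ and let $b$ act by exterior plus interior multiplication. Then
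\begin{equation}\label{cliff}
\<bz,b'z\>=\<b,b'\>|z|^2\qquad\text{for }b,b'\in\R^d,\ z\in\E.
\end{equation}
The test functions will be indexed by the vector space
\[
\cT=\{(\ell,t)\in{\rm Hom}(\cV,\E)\times\E:\ \ell(P)=-e_Pt\ \text{ for all }P\in\cP\}.
\]
One may choose $t$ freely, and $\ell$ freely on a complement of $\cP$. Thus
\begin{equation}\label{dimT}
\dim\cT=D(n+3-p).
\end{equation}
Given $(\ell,t)\in\cT$, define
\begin{equation}\label{Omega}
\Omega(P,w)=-e_P\,\ell(w)-(\bar P,w)\,t,\qquad P\in\cP,\ w\in\cV .
\end{equation}
By \eqref{PP} we have $\Omega(P,P)=0$. So $\Omega$ extends to a skew $\E$-valued form on $\cV$. We take the extension which vanishes on a fixed complement of $\cP$; it depends linearly on $(\ell,t)$. Finally set
\begin{equation}\label{test}
V=\ell(X),\qquad y=\ell(Y),\qquad\vp=\Omega(X,Y),\qquad f=uV+\vp .
\end{equation}
The components of $V$ belong to $\cV$. Both $uV$ and $\vp$ are admissible $\E$-valued functions.

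\begin{prop}\label{key}
For every $(\ell,t)\in\cT$,
\begin{equation}\label{keyeq}
Q(\psi f)\simeq-\int_\Si\Big(|\ho|^2|V|^2+n\,|uy-t|^2\Big)dA_\psi .
\end{equation}
\end{prop}

\begin{proof}
By \eqref{loc1} and \eqref{loc2} we have $Q(\psi f)\simeq I_1+2I_2+I_3$, where
\[
I_1=Q(\psi^2uV,uV),\qquad I_2=Q(\psi^2uV,\vp),\qquad I_3=Q(\psi^2\vp,\vp).
\]

We begin with $I_1$. On $\Gamma$,
\[
\cyc\s\<uV,J(uV)\>=\tfrac12\cyc\s\,\p_\mu|V|^2-\cyc\s h(\mu,\mu)\<uV,u^*V\>=0
\]
by \eqref{neumann}, \eqref{cliff} and Proposition \ref{uprop}. Apply $\ell$ to \eqref{LX}, and recall that $\ell(\one)=-\ep t$ and $\ell(S)=-et$. Since $u$ acts on each sheet as a constant isometry of $\E$, \eqref{Q2} gives
\begin{align*}
I_1={}&-\int_\Si\Big(|\ho|^2|V|^2+n\<V,\ep t\>-nk\<V,y\>\Big)dA_\psi\\
&+\int_{\p\Si}\Big(-\<V,et\>+\cos\theta\<V,y\>-\delta\cos\theta|V|^2\Big)ds_\psi .
\end{align*}

Next, \eqref{Omega} and \eqref{products} give
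\[
\Omega(\one,Y)=-\ep y-kt,\qquad\Omega(S,\tilde Y)=-ey+\delta\,eV+\cos\theta\,t .
\]
Also $\<uV,eV\>=\cos\theta|V|^2$ on $\p\Si$. Hence, by \eqref{Qconf},
\begin{align*}
I_2={}&-n\int_\Si\Big(\<uV,\ep y\>+k\<uV,t\>\Big)dA_\psi\\
&+\int_{\p\Si}\Big(-\<uV,ey\>+\cos\theta\<uV,t\>+\delta\cos\theta|V|^2\Big)ds_\psi,\\
I_3={}&n\int_\Si\<\Omega(X,Y),\Omega(\one,Y)\>dA_\psi+\int_{\p\Si}\<\Omega(X,Y),\Omega(S,\tilde Y)\>ds_\psi .
\end{align*}

To evaluate $I_3$ we introduce the bilinear form
\[
G(v,w)=\<\ell(v),\ell(w)\>+\<t,\Omega(v,w)\>
\]
on $\cV$. For $P\in\cP$ it satisfies
\begin{equation}\label{G}
G(w,P)=(\bar P,w)|t|^2,\qquad G(P,w)=-2\<e_Pt,\ell(w)\>-(\bar P,w)|t|^2 .
\end{equation}
Put
\[
T(v,v';P,w)=\<\Omega(v,v'),\Omega(P,w)\>-(\bar P,v)G(v',w)+(\bar P,v')G(v,w).
\]
The first identity in \eqref{G} shows that $T(v,v';P,P)=0$. The second one and \eqref{PP} give
\begin{align*}
|\Omega(P,w)|^2&=|e_P|^2|\ell(w)|^2+2(\bar P,w)\<e_Pt,\ell(w)\>+(\bar P,w)^2|t|^2\\
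&=(\bar P,P)G(w,w)-(\bar P,w)G(P,w),
\end{align*}
which says that $T(P,w;P,w)=0$. So Proposition \ref{mink}(iii) applies. Using \eqref{products}, $\bar\one=-\one$ and $G(X,Y)=\<V,y\>+\<t,\vp\>$, we obtain
\begin{align*}
I_3\simeq{}&-n\int_\Si\Big(|y|^2+k\<V,y\>+k\<t,\vp\>\Big)dA_\psi\\
&+\int_{\p\Si}\cos\theta\Big(\<V,y\>+\<t,\vp\>-\delta|V|^2\Big)ds_\psi .
\end{align*}

The terms containing $\delta$ cancel in $I_1+2I_2+I_3$. What remains is
\begin{align}\label{sum}
Q(\psi f)\simeq{}&-\int_\Si|\ho|^2|V|^2dA_\psi-N_1+2N_2\\
&-n\int_\Si\Big(|y|^2+\<V,\ep t\>+k\<t,\vp\>+2\<uV,\ep y\>+2k\<uV,t\>\Big)dA_\psi,\notag
\end{align}
where
\begin{align*}
N_1&=\int_{\p\Si}\Big(\<t,eV\>+\cos\theta\<t,\vp\>\Big)ds_\psi,\\
N_2&=\int_{\p\Si}\Big(\cos\theta\,G(X,Y)-\<uV,ey\>+\cos\theta\<uV,t\>\Big)ds_\psi .
\end{align*}

We have $\Omega(X,S)=eV$ on $\p\Si$ and $\Omega(X,\one)=\ep V-t$. So Proposition \ref{mink}(i) with $\omega=\<t,\Omega\>$ gives
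\begin{equation}\label{N1}
N_1\simeq-n\int_\Si\Big(\<V,\ep t\>-|t|^2+k\<t,\vp\>\Big)dA_\psi .
\end{equation}
For $N_2$ we define, for $b\in\R^d$,
\begin{align*}
\Psi_b(P,v,w)={}&\<b,e_P\>G(v,w)-\<b\,\ell(v),e_P\,\ell(w)\>\\
&+(\bar P,v)\<b\,\ell(w),t\>-(\bar P,w)\<b\,\ell(v),t\>.
\end{align*}
By \eqref{cliff} we have $\Psi_b(P,v,v)=0$. In $\Psi_b(P,v,P)$ the first and third terms cancel by \eqref{G} and \eqref{cliff}, and the second and fourth cancel by \eqref{PP}. Apply Proposition \ref{mink}(ii) to $\Psi_b$ and $c=\<u,b\>$, and sum over an orthonormal basis of vectors $b$. This replaces $b$ by $u$. Since $\<u,e\>=\cos\theta$ on $\p\Si$ and $\<u,\ep\>=0$, the result is
\begin{equation}\label{N2}
N_2\simeq n\int_\Si\Big(\<uV,\ep y\>+\<uy,t\>+k\<uV,t\>\Big)dA_\psi .
\end{equation}
Substituting \eqref{N1} and \eqref{N2} in \eqref{sum}, we get
\[
Q(\psi f)\simeq-\int_\Si|\ho|^2|V|^2dA_\psi-n\int_\Si\Big(|y|^2-2\<uy,t\>+|t|^2\Big)dA_\psi .
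\]
As $|uy|=|y|$, this is \eqref{keyeq}.
\end{proof}

\subsection{The index estimate}\

\begin{prop}\label{rank}
Suppose that $\ind\Si<\infty$. Then $\int_\Si|h|^2dA<\infty$, and the non-negative quadratic form
\[
F(\ell,t)=\int_\Si\s\Big(|\ho|^2|V|^2+n\,|uy-t|^2\Big)dA
\]
on $\cT$ has rank at most $D\cdot\ind\Si$.
\end{prop}

\begin{proof}
There is a compact set $Z\subset\Si$ such that $Q\ge0$ on all functions in $\cF$ supported outside $Z$. Otherwise we would find infinitely many negative directions with disjoint supports.

For each point of $\M$ there is $(\ell,t)\in\cT$ with $\ell(X)\ne0$. This is clear if $X\notin\cP$. If $X\in\cP$, then $e_X\neq0$, since $e_P=0$ only when $P=c_0\one$ with $c_0K=0$, and then $(P,\one)=0\ne(X,\one)$. So any $t\ne0$ will do. Consequently the sum of $|V|^2$ over a basis of $\cT$ has a positive lower bound on the bounded set $x(\Si)$.

Let $\psi$ be supported outside $Z$. Summing \eqref{keyeq} over this basis, we find
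\[
\int_\Si\psi^2|\ho|^2dA\le C\int_\Si\Big(|\n\psi|^2+|\psi||\n\psi|(1+|\ho|)\Big)dA .
\]
By Young's inequality, $\int\psi^2|\ho|^2\le C'\int(|\n\psi|^2+\psi^2)$. Take $\psi=(1-\chi_{s_0})\chi_s$, where $\chi_{s_0}=1$ near $Z$, and let $s\to\infty$. Fatou's lemma gives $|h|\in L^2(\Si)$.

It follows that the error \eqref{error} tends to zero for $\psi=\chi_s$. So $Q(\chi_sf)\to-F(\ell,t)$ for each $(\ell,t)\in\cT$. If $F$ is positive definite on a subspace of dimension $r$, then $(\ell,t)\mapsto Q(\chi_sf)$ is negative definite on that subspace for large $s$. The form $Q$ on $\cF\otimes\E$ is the direct sum of $D$ copies of $Q$ on $\cF$, so its index is $D\cdot\ind\Si$. Hence $r\le D\cdot\ind\Si$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thmC} and \ref{thmA}]
Suppose that $\ho\ne0$ on a non-empty open set $O\subset\Si$. We may assume that the index is finite. If $F(\ell,t)=0$, then each component of $V$ is a function in $\cV$ which vanishes on $x(O)$. The zero set of a nonzero function in $\cV$ is a sphere, a point or empty, so it cannot contain $x(O)$. Therefore $\ell=0$. Then $y=0$, and hence $t=0$.

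Thus $F$ is positive definite on $\cT$. By \eqref{dimT} and Proposition \ref{rank}, $\ind\Si\ge n+3-p$. If $\Si$ is also stable, then \eqref{indstable} gives $p+m\ge n+4$. This proves Theorem \ref{thmC}, and Theorem \ref{thmA} is the case $p=1$.
\end{proof}

\begin{remark}
Formula \eqref{model} is Proposition \ref{key} for $\R^d=\E=\mathbb C$, with $b$ acting by $z\mapsto b\bar z$, and with $u=1$, $e=e^{i\theta}$, $\ep=0$.
\end{remark}

\begin{remark}
The proof does not use $p\ge1$. In particular, a closed non-umbilical hypersurface of constant mean curvature in $\Sp^{n+1}$ has index at least $n+2$ among volume-preserving variations. This was proved in \cite{ABP} under the additional assumption of constant scalar curvature.
\end{remark}

\subsection{Sharpness}\label{sharp}\

Let $1\le p\le n+2$ and $B=\{x\in\Sp^{n+1}:x_1,\dots,x_p\ge0\}$. Let $\Si$ be the part in $B$ of the minimal Clifford hypersurface
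\[
\Sp^1\big(\sqrt{1/n}\big)\times\Sp^{n-1}\big(\sqrt{(n-1)/n}\big).
\]
It meets all walls orthogonally. Condition \eqref{cond2} holds with $m=2$ and orthonormal vectors $a_1-a_2,e_1,\dots,e_p$, and $Q(f)=\int_\Si(|\n f|^2-2nf^2)dA$.

The Neumann eigenfunctions of $\Si$ are the eigenfunctions of the closed hypersurface which are even in $x_1,\dots,x_p$. Those with eigenvalue below $2n$ are spanned by $1,x_{p+1},\dots,x_{n+2}$. Hence $\ind\Si=n+3-p$. For $p=n+2$ only the constants remain. Then $\Si$ is stable and not umbilical, and $p+m=n+4$.

The linear independence of the $e_\alpha$ is needed as well. A short round cylinder meeting two parallel hyperplanes orthogonally is stable, and it satisfies the equations \eqref{cond2} with $e_2=-e_1$.

\section{The Position of the Spheres}\label{sec5}

In this section $\Si$ is totally umbilical. Then $Y$ is constant on each sheet, and the sheet lies on the sphere corresponding to $Y$. Let $\cW\subset\cV$ be the span of $\cP$ and the values of $Y$. Let $\cC$ be the space of admissible functions which are constant on each sheet.

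\begin{prop}\label{alt}
If $\Si$ is stable, then one of the following holds.
\begin{itemize}
\item[(a)] $\dim\cW\le p+m-1$.
\item[(b)] $\dim\cW\le p+m$, and there is a linear map $\pi:\cW\to\R^d$ with $\pi(P)=e_P$ for $P\in\cP$ and $\pi(Y)=-u$ on every sheet.
\end{itemize}
\end{prop}

\begin{proof}
By Proposition \ref{rank}, \eqref{indstable} and \eqref{dimT}, the null space $\cT_0$ of $F$ has dimension at least $D(n+4-p-m)$. Let $\mathcal N\subset\cV\oplus\R^d$ be spanned by the pairs $(P,e_P)$ and $(Y,-u)$. Then $\cT_0$ consists of those $(\ell,t)$ for which $\ell(v)+bt=0$ for all $(v,b)\in\mathcal N$.

If $\mathcal N$ contains a pair $(0,b)$ with $b\ne0$, then $t=0$ on $\cT_0$, and $\dim\cT_0=D(n+3-\dim\cW)$. This gives (a). Otherwise $\mathcal N$ is the graph of a linear map $\pi$, and $\dim\cT_0=D(n+4-\dim\cW)$. This gives (b).
\end{proof}

The next proof cuts a Jacobi field along its nodal set. Arguments of this kind were used for bubble clusters in \cite{HMRR,MN}.

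\begin{prop}\label{cocycle}
If $\dim\cW\le n+1$, then $\ind\Si\ge\dim\cC$.
\end{prop}

\begin{proof}
The space $\cW^\perp$ has dimension at least two and lies in $\one^\perp$, where $(U,U)>0$ for all non-constant $U$. So there are $U,W\in\cW^\perp$ with $U\neq0$, $(W,W)=1$ and $(U,W)=0$. For any $U_1,U_2\in\cW^\perp$, \eqref{lorentz} and \eqref{lapXY} give
\[
\Delta U_1=-n(K+k^2)U_1,\qquad\<\n U_1,\n U_2\>=(U_1,U_2)-(K+k^2)U_1U_2 .
\]
Hence the vector field $W(U\n W-W\n U)$ has divergence $U$. It is tangent to the boundary of each sheet, because $\hat\mu\in\cW+\R X$ both on $\Gamma$ and on $\p\Si$. The divergence theorem with the cut-offs $\chi_s$ shows that $U$ has mean zero on each sheet.

The function $U$ does not vanish identically on a sheet, since it would then be a nonzero multiple of the unit vector $Y$, to which it is orthogonal. So $U$ changes sign on every sheet. In particular $U$ is not constant, and $|\n U|^2=(U,U)>0$ where $U=0$.

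Let $c\in\cC$. By \eqref{LX} we have $L(cU)=0$ and $R(cU)=0$. At a point of $\Gamma$, the only linear relation among the three vectors $Y$ is $\cyc\s Y=0$. So near this point $c=(W',Y)$ for some $W'\in\cV$, and
\[
cU=(U,X)(W',Y)-(W',X)(U,Y)
\]
is of the form $\vp_\omega$. By Proposition \ref{conf}, $J(cU)$ is the same on the three sheets. Thus $Q(\,\cdot\,,cU)=0$ on $\cF$. With $U_+=\max(U,0)$, \eqref{Q1} now gives
\[
Q(\chi_scU_+)=Q(\chi_s^2cU_+,cU)+\int_\Si\s c^2U_+^2|\n\chi_s|^2dA\longrightarrow0 .
\]

Choose a smooth function $\eta\ge0$ with compact support in the interior of the sheets, positive at some zero of $U$ on each sheet. For large $s$, integration by parts on $\{U>0\}$ gives
\[
Q(\chi_scU_+,c\eta)=-\int_{\{U=0\}}\s c^2\eta\,|\n U|\,ds,
\]
which is negative definite in $c$. Therefore $c\mapsto Q\big(c(\chi_sU_++\rho\eta)\big)$ is negative definite on $\cC$ if we first choose $\rho>0$ small and then $s$ large.
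\end{proof}

\begin{theorem}\label{thmD}
Let $\Si$ be a connected stable capillary cluster in which all $m$ fluids occur, and assume \eqref{cond2}. Suppose that either
\begin{itemize}
\item[(i)] $p+m\le n+1$, or
\item[(ii)] $p=1$, $m=3$, and $a_1-a_3$, $a_2-a_3$, $e_1$ are linearly independent.
\end{itemize}
Then there are $Y_1,\dots,Y_m\in\cV$ with $\s_{ij}Y=Y_i-Y_j$ on $\Si_{ij}$. In particular, all of $\Si_{ij}$ lies on the sphere $\{Y_i=Y_j\}$.
\end{theorem}

\begin{proof}
By Theorem \ref{thmC}, $\Si$ is totally umbilical. Suppose first that $\dim\cW\le n+1$. Then $\dim\cC\le m-1$ by Proposition \ref{cocycle} and \eqref{indstable}. Since $\Si$ is connected and all fluids occur, the functions $(c_i-c_j)/\s_{ij}$ with $c_1,\dots,c_m\in\R$ form a subspace of $\cC$ of dimension $m-1$. So they exhaust $\cC$. The components of $Y$ lie in $\cC$, and the claim follows.

By Proposition \ref{alt}, it remains to treat case (ii) under alternative (b). By connectedness every sheet meets $\Gamma$, where $\cyc\s Y=0$. So it suffices to show that $Y$ depends only on the label of a sheet. We have $\dim\cW\le4$, and the image of $\pi$ contains $a_1-a_3$, $a_2-a_3$, $e_1$ and $\ep$. If $K=1$, then $\pi$ is injective and $Y=-\pi^{-1}(u)$, as required.

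If $K=0$, then $\ker\pi=\R\one$. So the label determines $Y$ up to a multiple of $\one$. Since $(Y+c\one,Y+c\one)=1-2ck$, it determines $Y$ when $k\neq0$. If the three curvatures $k_{ij}$ are not all zero, then at least two of them are nonzero by \eqref{laplace}. The relation $\cyc\s Y=0$ then determines $Y$ for the third label as well.

Finally let all $k_{ij}$ vanish. Then the sheets are flat, and their normals depend only on the label and span a plane. As $n\ge2$, there is a non-constant linear function $z$ whose gradient is orthogonal to this plane. On each sheet $z$ is harmonic and non-constant, and $\p_\mu z=0$ along $\Gamma$. On a sheet disjoint from $\p\Si$, integration by parts with the cut-offs $\chi_s$ would give $\int|\n z|^2dA=0$. So every sheet meets the wall, and satisfies $(S_1,Y)=-\cos\theta=-\<u,e_1\>$. This determines $Y$ unless $(S_1,\one)=0$.

If $(S_1,\one)=0$, then $S_1$ is affine. It is harmonic on the sheets and vanishes on $\p\Si$. Integration by parts and \eqref{neumann} give $\int_\Si\s|\n S_1|^2dA=0$, which contradicts $\p_\mu S_1=\sin\theta>0$.
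\end{proof}

Theorem \ref{thmB} is case (ii). The common $(n-1)$-sphere is $\{Y_1=Y_2=Y_3\}$, and it contains the junction.

\appendix
\section{Extension of multilinear forms}\label{app}

Let $\cP$ be a subspace of a finite-dimensional real vector space $\cV$.

\begin{prop}\label{algebra}
{\rm(i)} A form $\Psi$ as in Proposition \ref{mink}(ii) is the restriction of an alternating $3$-form on $\cV$.

{\rm(ii)} A form $T$ as in Proposition \ref{mink}(iii) is the restriction of
\[
\Phi+\sum_r(\omega_r\otimes\omega_r'-\omega_r'\otimes\omega_r),
\]
where $\Phi$ is an alternating $4$-form and $\omega_r,\omega_r'$ are skew bilinear forms on $\cV$.
\end{prop}

\begin{proof}
Fix a basis of $\cV$ containing a basis of $\cP$. Consider a multilinear form on a product of copies of $\cP$ and $\cV$. Suppose that its value on a tuple of basis vectors is multiplied by the sign of any permutation which keeps the tuple in the domain. Then the form extends to an alternating form on $\cV$: we rearrange a tuple into the domain when this is possible, and assign the value zero otherwise.

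(i) By polarization, $\Psi$ is skew in its last two arguments. It is also skew in the first and third when both lie in $\cP$. Every permutation in question is a composition of such exchanges.

(ii) Put
\[
\Phi(P,w,P',w')=\tfrac12\big(T(P,w;P',w')+T(P',w';P,w)\big).
\]
The expression $\Phi(P,w,P,w')$ is symmetric in $w,w'$ and vanishes for $w=w'$ by \eqref{Tcond}. So it is zero, and $\Phi$ is skew in $P,P'$. As $\Phi$ is symmetric under exchange of the two pairs, it is also skew in $w,w'$. Moreover $\Phi(P,P,P',w')=0$, so $\Phi$ is skew in its first two arguments when both lie in $\cP$. Every permutation in question is a composition of these three exchanges. Hence $\Phi$ extends to an alternating $4$-form on $\cV$.

Let $\mathcal U=\cP\wedge\cV\subset\Lambda^2\cV$. The kernel of $\cP\otimes\cV\to\mathcal U$ is spanned by the tensors $P\otimes P$. So by \eqref{Tcond}, $T-\Phi$ defines a bilinear form on $\Lambda^2\cV\times\mathcal U$. By the definition of $\Phi$ it is skew on $\mathcal U\times\mathcal U$. It therefore extends to a skew bilinear form on $\Lambda^2\cV$, and any such form is a finite sum of terms $\omega\otimes\omega'-\omega'\otimes\omega$.
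\end{proof}

\end{document}
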